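\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\N}{{\bf N}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fg}{\mathfrak g}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ad}{\operatorname{Ad}}

\begin{document}

\title[Coarse embeddings of semisimple groups]
{Coarse embeddings of semisimple groups:\\ asymptotic cones, $L^1$-geometry\\ and superrigidity}
\author{Claude}
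\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if a semisimple group over a local field embeds coarsely in a graph of bounded degree, then the separable subsets of its asymptotic cones have bi-Lipschitz embeddings in the cones of the graph. We also show that simple groups of higher rank have no quasi-isometric embedding in $L^1$. It follows that lattices in higher rank simple Lie groups embed coarsely in no mapping class group and in no cocompactly cubulated group. For semisimple targets of any rank we prove a superrigidity theorem: a coarse embedding forces an inclusion of the patterns of roots and, in higher rank, it remembers the type of the field and the commutation relations. For real groups without rank one factors, this decides when a coarse embedding exists, if the source is split or if the target has the same rank and a reduced root system.

\vspace*{2mm}\noindent{2020 Mathematics Subject Classification:} 20F65, 20F69, 20G25, 22E40, 46B85, 51F30, 53C35.

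\vspace*{2mm}\noindent{Keywords and Phrases:} coarse embedding, symmetric space, Bruhat--Tits building, asymptotic cone, cut metric, cocycle, root system.
\end{abstract}

\tableofcontents

\section{Introduction}\label{s1}

Let $G$ be a semisimple group over a local field, or a finite product of such groups (conventions are fixed at the end of this introduction). Bourdon and R\'emy \cite{BR} proved that continuous $L^p$-cohomology is invariant under quasi-isometry. This let them trade $G$ for a parabolic subgroup, in order to test Gromov's prediction \cite{G} that $L^p$-cohomology detects the rank. The predicted vanishing below the rank has since been established, see \cite{BBBS}.

Such invariants compare $G$ only with spaces quasi-isometric to it. Here we ask how much of the algebraic structure of $G$ is imposed on a space which merely contains $G$ in the coarse sense. We keep the passage to a parabolic subgroup, but we exploit its amenability instead of its cohomology.

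A map $F$ between metric spaces is \emph{coarsely Lipschitz} if $d(Fx,Fy)\leqslant L\,d(x,y)+L$ for some $L$. It is a \emph{coarse embedding} if moreover $d(Fx,Fy)\to\infty$ as $d(x,y)\to\infty$. A coarsely Lipschitz map on a discrete space is \emph{regular} \cite{BST} if the preimages of unit balls have bounded cardinality. Injective Lipschitz maps between finitely generated groups are regular, and so are the restrictions to nets of coarse embeddings of $G$. We work with a still weaker notion.

\begin{definition}\label{def}
(1) A uniformly discrete subset $\Lambda\subset G$ is \emph{thick} if there is a probability measure $\nu$ on $G$ such that $\sup_{s\in G}\int d(gs,\Lambda)^p\,d\nu(g)<\infty$ for every $p\in\N$.

(2) A coarsely Lipschitz map $F$ from $\Lambda$ to a metric space $Y$ is \emph{non-collapsing} if there are a constant $C_0$ and a non-decreasing function $\eta(R)=o(R)$ such that, for all $x\in\Lambda$ and $R,\rho\geqslant0$,
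\begin{equation}\label{NC}
\#\{y\in\Lambda : d(x,y)\leqslant R,\ d(Fx,Fy)\leqslant\rho\}\leqslant e^{C_0\rho+\eta(R)}.
\end{equation}
\end{definition}

Nets of $G$, in particular cocompact lattices, are thick. So are irreducible lattices in real groups: take for $\nu$ the Haar measure on a fundamental domain, and use the exponential decay of the volume of cusps \cite{KlM}. In rank $\geqslant2$, their word metric is equivalent to the induced one \cite{LMR}.

A quasi-isometric embedding of $\Lambda$ in any metric space is non-collapsing. Suppose now that $Y$ is a connected graph of bounded degree or a semisimple group. Let $Z$ be a connected graph of \emph{subexponential growth}, meaning that $\sup_z\#B(z,R)=e^{o(R)}$. Counting unit balls shows that the first component of a regular map $\Lambda\to Y\times Z$ is non-collapsing. The letter $Z$ keeps this meaning below; one may take a point, or $\Z^d$.

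Our first result holds for arbitrary targets.

\begin{theorem}\label{thm1}
Let $\Lambda\subset G$ be thick and let $F:\Lambda\to Y$ be non-collapsing. There is a constant $K$ such that every separable subset of every asymptotic cone of $G$ has a $K$-bi-Lipschitz embedding in an asymptotic cone of $Y$.
\end{theorem}

For example, if there is a regular map $\Lambda\to Y\times Z$, then some cone of $Y$ contains a bi-Lipschitz copy of $\R^{\rk G}$. Monotonicity of the rank is due to Bensaid \cite{Ben} for coarse embeddings in cocompact CAT(0) spaces and in mapping class groups; his proof uses filling functions. Obstructions to regular maps with values in the product of a hyperbolic and a nilpotent group were found by Hume, Mackay and Tessera \cite{HMT}.

Theorem \ref{thm1} transports much more than flats, and our second result takes advantage of this.

\begin{theorem}\label{thm2}
If $G$ has a factor of rank $\geqslant2$, then some asymptotic cone of $G$ contains a countable subset which has no bi-Lipschitz embedding in an $L^1$-space.
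\end{theorem}

\begin{corollary}\label{cor1}
Suppose that $G$ has a factor of rank $\geqslant2$, and let $\Lambda\subset G$ be thick.
\begin{enumerate}
\item There is no quasi-isometric embedding of $\Lambda$ in an $L^1$-space.
\item There is no regular map $\Lambda\to Y\times Z$, where $Y$ is a graph of bounded degree which is coarse median of finite rank.
\end{enumerate}
\end{corollary}

Item (1) applies to ${\rm SL}_3(\Z)$, and to all irreducible symmetric spaces of non-compact type and Bruhat--Tits buildings of higher rank. Item (2) applies when $Y$ is a mapping class group, a hierarchically hyperbolic group \cite{BHS}, a cocompactly cubulated group or a finite product of hyperbolic groups. It is a coarse counterpart of the theorem of Farb, Kaimanovich and Masur on homomorphisms from lattices to mapping class groups \cite{FM,KaM}. The closest earlier result known to us is Haettel's theorem that higher rank lattices are not themselves coarse median \cite{Hae}.

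For semisimple targets one would like a complete answer to the following question.

\begin{question}\label{qu}
For which semisimple groups $G$ and $G'$ does $G$ embed coarsely in $G'$?
\end{question}

Fisher and Whyte \cite{FW} studied quasi-isometric embeddings between spaces of equal rank (see also \cite{FN}, and \cite{BBP} for a recent cubical analogue). They showed that these induce inclusions of the patterns of walls. They also found exotic embeddings, such as one of ${\rm SL}_3(\R)$ in ${\rm Sp}_4(\R)$, which come from homomorphisms between Iwasawa subgroups. The next theorem assumes neither a linear lower bound nor equality of the ranks. We denote by $\fa$ the model flat of $G$ and, for real groups, by $\fa\ltimes\fn$ the Iwasawa subalgebra. Two local fields have the \emph{same type} if they are both archimedean, both $p$-adic for the same $p$, or both of the same positive characteristic.

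\begin{theorem}\label{thm3}
Let $G$ and $G'$ be semisimple groups. Suppose that there is a non-collapsing map from a thick subset of $G$ to $G'$.
\begin{enumerate}
\item There is an injective linear map $\ell:\fa\to\fa'$ such that every root of $G$ is a positive multiple of $\chi\circ\ell$ for some root $\chi$ of $G'$.
\item If $G$ is almost simple of rank $\geqslant2$ over $k$, then $G'$ has a factor of rank $\geqslant\rk G$ whose field has the same type as $k$.
\item If $G$ and $G'$ are real and $G$ has no factor of rank one, then $\ell$ extends to an injective linear map $\psi:\fa\ltimes\fn\to\fa'\ltimes\fn'$ with $\psi(\fn)\subset\fn'$. This map preserves all brackets between elements of $\fa$ and root vectors, except possibly the brackets of two vectors of $\fg_\alpha\oplus\fg_{2\alpha}$ for one and the same simple root $\alpha$.
\end{enumerate}
\end{theorem}

The exception in (3) often disappears, and Question \ref{qu} then reduces to algebra.

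\begin{corollary}\label{cor2}
Let $G$ and $G'$ be real semisimple groups, and suppose that $G$ has no factor of rank one. Suppose also that $G$ is split, or that $\rk G=\rk G'$ and the root system of $G'$ is reduced. The following are equivalent.
\begin{enumerate}
\item[(a)] Some thick subset of $G$ has a regular map to $G'\times Z$ for some $Z$.
\item[(b)] $G$ embeds coarsely in $G'$.
\item[(c)] $G$ embeds quasi-isometrically in $G'$.
\item[(d)] The Lie algebra $\fa\ltimes\fn$ embeds in $\fa'\ltimes\fn'$.
\end{enumerate}
\end{corollary}

The method is as follows. The limits of translates of $F$ carry a probability measure which is invariant under a cocompact solvable subgroup $S$. A small perturbation in $S$ spreads one end of a long segment over exponentially many places. By \eqref{NC}, a random translate of $F$ therefore distorts no given segment, and this gives Theorem \ref{thm1}. For Theorem \ref{thm2}, averaging and rescaling turn the cuts of an $L^1$-metric into half-spaces on flats, and one commutation relation between root groups prevents them from separating certain points. For Theorem \ref{thm3}, the random map is a cocycle whose Lyapunov exponents define $\ell$; the commutation relations make it a homomorphism on the non-simple root groups.

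Several of these ideas have a history. Invariant measures on spaces of quasi-isometries of amenable groups were used by Shalom \cite{Sha}, following Gromov \cite{G}. Averaging an embedding over an amenable group is classical, see \cite{NP}. The reduction of $L^1$-metrics to monotone cuts is due to Lee--Raghavendra \cite{LR} and Cheeger--Kleiner \cite{CK}. Lyapunov exponents entered superrigidity with Margulis (see \cite{Z} for cocycles), and our use of commutators between rays of exponents is akin to that of Einsiedler--Katok \cite{EK}.

\subsection*{Conventions on semisimple groups}
A \emph{semisimple group} is a finite product of \emph{factors} ${\bf G}_i(k_i)$, where $k_i$ is a local field and ${\bf G}_i$ is a connected, isotropic, almost $k_i$-simple algebraic group. Complex groups are viewed as real ones. The rank is the sum of the $k_i$-ranks. We embed each ${\bf G}_i$ in a special linear group, and we let $|g|$ be the largest of the numbers $\log\|g_i^{\pm1}\|$, for operator norms. The pseudo-metric $d(g,h)=|g^{-1}h|$ is continuous, proper and left-invariant. It makes $G$ quasi-isometric to the associated product of symmetric spaces and buildings. A subset of $G$ is \emph{uniformly discrete} if the elements $x^{-1}y$, for $x\neq y$ in it, avoid a neighborhood of $1$. It is a \emph{net} if it is also coarsely dense. Asymptotic cones are taken with arbitrary sequences of base points.

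\subsection*{Remarks and Questions}

\textbf{1)} Some growth hypothesis on the target is needed: spaces of bounded geometry and finite asymptotic dimension embed coarsely in finite products of trees of unbounded degree \cite{Dra}. Horospheres show that Euclidean factors cannot be allowed in the source. Rank one has to be excluded from Theorem \ref{thm3}\,(2), since regular trees embed quasi-isometrically in the hyperbolic plane.

\textbf{2)} We do not know whether the exception in Theorem \ref{thm3}\,(3) can always be removed. Corollary \ref{cor2} concerns the existence of embeddings; we do not prove that a given coarse embedding is quasi-isometric. Is this so when $G$ is almost simple and $\rk G=\rk G'\geqslant2$?

\subsection*{Organization of the paper}
Section \ref{s2} collects facts about the group $S$. Section \ref{s3} introduces random translates and proves Theorem \ref{thm1}. Theorem \ref{thm2} and Corollary \ref{cor1} are proved in Section \ref{s4}. Sections \ref{s5}, \ref{s6} and \ref{s7} establish the three items of Theorem \ref{thm3} in turn. The last one also contains the proof of Corollary \ref{cor2}, and examples.

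\section{Triangular subgroups}\label{s2}

We recall the structure theory that we need, for which we refer to \cite[\S\S 3, 7]{BT} and \cite[\S 21]{Bor}. We then prove a volume estimate.

Choose in each factor of $G$ a maximal split torus and a minimal parabolic subgroup containing it. Let $T$ and $N$ be the products of the groups of rational points of these tori and of the unipotent radicals, and set $S=T\ltimes N$. Choose $\varpi_i\in k_i$ with $0<|\varpi_i|<1$, positive if $k_i=\R$. The values at $\varpi_i$ of the cocharacters generate a subgroup $A\simeq\Z^r$ of $T$, where $r=\rk G$. The groups $AN$ and $S$ are closed and cocompact in $G$. We set $\fa=A\otimes\R$; for real groups this is the Lie algebra of $T$. If $\alpha$ is a root, $t^\alpha$ denotes its value at $t\in T$, and $\alpha(t)=\log|t^\alpha|$. In this way roots become linear forms on $\fa$.

\medskip\noindent
{\bf (S1)} \emph{Coordinates.} Let $\chi_1,\dots,\chi_q$ be the positive roots, listed by non-decreasing height. There are vector spaces $W_j$ and polynomial maps $x_j:W_j\to N$ such that $tx_j(v)t^{-1}=x_j(t^{\chi_j}v)$, and such that $(v_j)\mapsto x_1(v_1)\cdots x_q(v_q)$ is a bijection onto $N$ with polynomial inverse. The subgroups $N_j=\{v_1=\dots=v_{j-1}=0\}$ form a central series, and $v_j$ identifies $N_j/N_{j+1}$ with $W_j$.

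\medskip\noindent
{\bf (S2)} \emph{Lengths.} Up to multiplicative and additive constants, $|t|$ equals $\max_\alpha|\alpha(t)|$ for $t\in T$, $|n|$ equals $\max_j\log^+\|v_j\|$ for $n\in N$, and $|nt|$ equals $|n|+|t|$.

\medskip\noindent
{\bf (S3)} \emph{Root groups.} Let $\Phi$ be the set of non-divisible positive roots. For $\alpha\in\Phi$, let $U_\alpha\subset N$ be the subgroup with Lie algebra $\fg_\alpha\oplus\fg_{2\alpha}$. These subgroups generate $N$. If $x\in U_\alpha$ and $\alpha(a)\geqslant0$, the sequence $(a^{-m}xa^m)_{m\geqslant0}$ is bounded. If $x\in U_\alpha$ and $y\in U_\beta$ with $\alpha\neq\beta$, then $[x,y]=xyx^{-1}y^{-1}$ lies in the product of the $U_\gamma$ with $\gamma$ \emph{between} $\alpha$ and $\beta$, that is, with $\gamma\in\R_{>0}\alpha+\R_{>0}\beta$.

\medskip\noindent
{\bf (S4)} \emph{Chevalley's formula.} Let $G$ be almost simple over $k$. By \cite[Th.\ 7.2]{BT} it contains a split subgroup with maximal torus $T$, which has one root group $V_\alpha\simeq(k,+)$ in each $U_\alpha$. Let $\gamma$ be a non-simple positive root of this subgroup. Choose a simple root $\beta$ such that $\gamma-\beta$ is a root, and let $\delta$ be the lowest root of the $\beta$-string through $\gamma$. Then $\delta$ is positive and of smaller height than $\gamma$, and the coefficient of $\gamma$ in the commutator formula for $(\beta,\delta)$ is $\pm1$. Hence, given any $w_\gamma\in V_\gamma$, there are $x\in V_\beta$ and $y\in V_\delta$ with
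\begin{equation}\label{chev}
[x,y]=\prod_\varepsilon w_\varepsilon,\qquad w_\varepsilon\in V_\varepsilon,
\end{equation}
where $\varepsilon$ runs over the roots between $\beta$ and $\delta$, one of which is $\gamma$.

\medskip
Fix a compact neighborhood $B$ of $1$ in $S$, and the left Haar measure $\mathcal H$ on $S$ with $\mathcal H(B)=1$.

\begin{lemma}\label{spread}
There are constants $\kappa>0$ and $C_M$ $(M>0)$ with the following property. For each $s\in S$, one of the two elements $s'=s^{\pm1}$ satisfies
$$\mathcal H\{b\in B: d(bs',y)\leqslant M\}\leqslant C_M\,e^{-\kappa|s|}\qquad\text{for all } y\in G,\ M>0.$$
\end{lemma}

\begin{proof}
Write $s=nt$. For each simple root $\alpha$, fix $b_\alpha\in U_\alpha$ with non-zero $\alpha$-coordinate. This coordinate is a homomorphism on $N$, so conjugation by $s^{\pm1}$ multiplies it by $(t^\alpha)^{\pm1}$. By (S2), for some $\alpha$ and some $s'=s^{\pm1}$,
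$$|s'^{-1}b_\alpha s'|\geqslant\kappa_1|t|-C.$$
Next fix $t_0\in T$ with $t_0^{\chi_j}\neq1$ for all $j$. The $j$-th coordinate of $n^{-1}t_0nt_0^{-1}$ is $(t_0^{\chi_j}-1)v_j$ plus a polynomial in the earlier coordinates of $n$. So $n$ is a polynomial function of $n^{-1}t_0nt_0^{-1}$, and
$$|s^{-1}t_0s|\geqslant\kappa_2|n|-2|t|-C.$$
Together these inequalities give $s'=s^{\pm1}$, and $b_0$ in a fixed finite subset of $S$, with $|s'^{-1}b_0s'|\geqslant\kappa_3|s|-C$. Here the $\kappa_i>0$ and $C$ do not depend on $s$.

Replacing $b_0$ by its inverse if necessary, we find in one factor a matrix entry $P(b)$ of $s'^{-1}bs'$ with $|P(b_0)|\geqslant C^{-1}e^{\kappa_3|s|}$. After multiplication by a fixed character of $T$, the function $P$ is a polynomial of bounded degree in the coordinates of $T\times N$. Its largest coefficient $\|P\|$ is thus at least a constant times $e^{\kappa_3|s|}$. For polynomials of bounded degree over a local field, the set $\{|P|\leqslant\epsilon\|P\|\}$ meets a fixed compact set in measure $O(\epsilon^{\kappa_4})$, for some $\kappa_4>0$ \cite{KT}. Therefore
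$$\mathcal H\{b\in B^{-1}B:|s'^{-1}bs'|\leqslant2M\}\leqslant C_M\,e^{-\kappa_3\kappa_4|s|}.$$
If $b_1$ and $b_2$ belong to the set in the statement, then $b_1^{-1}b_2$ belongs to this last set. The lemma follows by left invariance of $\mathcal H$.
\end{proof}

\section{Random translates and asymptotic cones}\label{s3}

In this section we replace a non-collapsing map $F:\Lambda\to Y$ by a random map with $S$-invariant law. We show that it is undistorted with high probability (Proposition \ref{generic}), and we deduce Theorem \ref{thm1}.

\subsection*{The space of translates}
Set $\tau(x,y)=d(Fx,Fy)$. To $g\in G$ we attach the closed subset
$$\omega_g=\bigl\{\bigl(g^{-1}x,g^{-1}y,\tau(x,y)\bigr):x,y\in\Lambda\bigr\}\subset G\times G\times[0,\infty).$$
Let $\Omega$ be the closure of $\{\omega_g\}$ in the Chabauty topology. It is a compact metrizable space, with a continuous right action of $G$ such that $\omega_gs=\omega_{gs}$. Since $\Lambda$ is uniformly discrete and $F$ is coarsely Lipschitz, each $\omega\in\Omega$ is the graph of a pseudo-metric $\tau_\omega$ on a uniformly discrete, possibly empty, set $\Lambda_\omega\subset G$. Every finite piece of $(\Lambda_\omega,\tau_\omega)$ is a limit of translates of finite pieces of $(\Lambda,\tau)$. So $\tau_\omega\leqslant Ld+L$, and \eqref{NC} holds for all $\tau_\omega$ once $\eta(R)$ is replaced by $\eta(R+1)+C_0$.

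The function $\Delta(\omega)=d(1,\Lambda_\omega)\in[0,\infty]$ is continuous. Let $C_p$ be the supremum in Definition \ref{def}\,(1). Consider the probability measures on $\Omega$ for which $\omega\mapsto\Delta(\omega s)^p$ has integral $\leqslant C_p$, for all $s\in S$ and $p\in\N$. They form a compact convex $S$-invariant set, which contains the image of $\nu$. As $S$ is solvable, it fixes a point of this set. Passing to an ergodic component, we get an \emph{$S$-invariant ergodic probability measure $\mu$ on $\Omega$ with $\Delta\in L^p(\mu)$ for all $p<\infty$}.

Discard the empty configuration, and choose in a Borel way a point $o(\omega)\in\Lambda_\omega$ of length $\Delta(\omega)$. For $s\in S$, the point $s\,o(\omega s)$ lies in $\Lambda_\omega$, at distance $\Delta(\omega s)$ from $s$. Define a pseudo-metric on $S$ by
$$d_\omega(s,t)=\tau_\omega\bigl(s\,o(\omega s),\,t\,o(\omega t)\bigr).$$
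For $g,s,t\in S$ it satisfies
\begin{equation}\label{stat}
d_\omega(gs,gt)=d_{\omega g}(s,t),\qquad d_\omega(s,t)\leqslant L\bigl(d(s,t)+\Delta(\omega s)+\Delta(\omega t)+1\bigr).
\end{equation}

\begin{proposition}\label{generic}
There is $\epsilon_0>0$ such that $\mu\{\omega:d_\omega(1,s)\leqslant\epsilon_0|s|\}$ tends to $0$ as $s\to\infty$ in $S$.
\end{proposition}

\begin{proof}
Choose $\epsilon_0>0$ with $C_0\epsilon_0<\kappa$, and call $q(s)$ the measure in question. Since $d_\omega(1,s^{-1})=d_{\omega s^{-1}}(s,1)$, we have $q(s)=q(s^{-1})$. So we may assume that Lemma \ref{spread} holds with $s'=s$. By \eqref{stat}, invariance of $\mu$ and Fubini's theorem,
$$q(s)=(\mu\times\mathcal H)\{(\omega,b)\in\Omega\times B:d_\omega(b,bs)\leqslant\epsilon_0|s|\}.$$
Fix $M>0$. The pairs for which one of $\Delta(\omega)$, $\Delta(\omega b)$, $\Delta(\omega bs)$ exceeds $M$ have measure at most $3\mu\{\Delta>M\}$. For any other pair in the above set, the point $y=bs\,o(\omega bs)$ of $\Lambda_\omega$ satisfies $d(bs,y)\leqslant M$, and
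$$d\bigl(o(\omega),y\bigr)\leqslant|s|+M',\qquad\tau_\omega\bigl(o(\omega),y\bigr)\leqslant d_\omega(1,b)+d_\omega(b,bs)\leqslant\epsilon_0|s|+M',$$
where $M'$ depends only on $M$, $L$ and $B$. For fixed $\omega$, inequality \eqref{NC} leaves at most $e^{C_0\epsilon_0|s|+o(|s|)}$ possibilities for $y$. By Lemma \ref{spread}, each of them accounts for a set of $b$ of measure at most $C_Me^{-\kappa|s|}$. Hence $\limsup q(s)\leqslant3\mu\{\Delta>M\}$, and we let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let the cone be given by an ultrafilter $\mathcal U$ and by scales $\lambda_m\to\infty$. Take a dense sequence of distinct points in the given subset. Since $S$ is cocompact, we may represent them by sequences $(s^i_m)_m$ in $S$. For $i\neq j$, the distance $d(s^i_m,s^j_m)$ tends to infinity along $\mathcal U$.

Fix $k\in\N$. By Proposition \ref{generic} and \eqref{stat}, the probability that
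$$\epsilon_0\,d(s^i_m,s^j_m)<d_\omega(s^i_m,s^j_m)<2L\,d(s^i_m,s^j_m)\qquad\text{for all }i<j\leqslant k$$
tends to $1$ along $\mathcal U$. When one such $\omega$ exists, approximating it by a translate gives points $y^1_m,\dots,y^k_m$ of $Y$ whose mutual distances obey the same bounds. For each $m$, choose such points for the largest possible $k\leqslant m$. This $k$ tends to infinity along $\mathcal U$. So the sequences $(y^i_m)_m$ define points of the cone of $Y$ with base points $y^1_m$ and scales $\lambda_m$, and $(s^i_m)\mapsto(y^i_m)$ is bi-Lipschitz with constants $\epsilon_0$ and $2L$. This map extends to the closure, because cones are complete.
\end{proof}

\section{Cuts and flats}\label{s4}

We now prove Theorem \ref{thm2}. We use the following standard facts \cite{DL}. A pseudo-metric on a countable set $\mathcal T$ is induced by a map to an $L^1$-space if and only if its restriction to each finite subset lies in the cut cone, which is closed and convex. In that case there is a measure $\pi$ on the set of subsets of $\mathcal T$, called \emph{cuts}, such that the distance between two points is the measure of the set of cuts which separate them.

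\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume that $G$ is almost simple. Solving \eqref{chev} for $w_\gamma$, we find $\gamma\in\Phi$ and a relation
$$w=x_1x_2\cdots x_k,\qquad 1\neq w\in U_\gamma,\quad x_i\in U_{\beta_i},\quad\beta_i\in\Phi\setminus\{\gamma\}.$$
Set $y_0=1$ and $y_i=x_1\cdots x_i$, so that $y_k=w$.

\smallskip\noindent{\bf Averaging and rescaling.}
Fix a non-principal ultrafilter $\mathcal U$ and use the scales $m!$. Each $u\in\Q^r=A\otimes\Q$ defines, for large $m$, a sequence $(m!\,u)_m$ in $A$. Let $\Sigma$ be the subgroup of the ultrapower of $S$ generated by these sequences and by the constant sequences $x_i$. It is countable and solvable, and it carries the left-invariant pseudo-metric $d_\infty(\sigma,\sigma')=\lim_{\mathcal U}d(\sigma_m,\sigma'_m)/m!$. The associated metric space is a countable subset of a cone of $G$.

Suppose that $f:(\Sigma,d_\infty)\to L^1$ is bi-Lipschitz. Let $\rho(\sigma,\sigma')$ be the value of a right-invariant mean on the bounded function $g\mapsto\|f(g\sigma)-f(g\sigma')\|$ of $g\in\Sigma$. Then $\rho$ is a left-invariant $L^1$ pseudo-metric, bi-Lipschitz equivalent to $d_\infty$. On $\mathcal T=\{0,\dots,k\}\times\Q^r$ we define another $L^1$ pseudo-metric by
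$$D\bigl((i,u),(j,v)\bigr)=\lim_{n\to\mathcal U}\frac1n\,\rho\bigl(y_i\cdot(nu),\,y_j\cdot(nv)\bigr).$$
It has three properties.
\begin{enumerate}
\item[(i)] $D((i,u),(i,v))=\|v-u\|$, where $\|u\|=\lim\rho(1,nu)/n$ is $\Q$-homogeneous.
\item[(ii)] $D((i-1,u),(i,u))=0$ if $\beta_i(u)\geqslant0$, and $D((0,u),(k,u))=0$ if $\gamma(u)\geqslant0$.
\item[(iii)] $D((0,u),(k,u))>0$ if $\gamma(u)<0$.
\end{enumerate}
Indeed (i) comes from left invariance and (ii) from (S3). For (iii), note that by (S2) the length $|a^{-1}wa|$ is at least a positive constant times $-\gamma(a)$, up to an additive constant.

\smallskip\noindent{\bf The cuts.}
Let $\pi$ be a cut measure for $D$. For a cut $E$, let $E_i\subset\Q^r$ be its trace on $\{i\}\times\Q^r$. By (i), $D$ is additive along segments. Hence, for almost every $E$, each $E_i$ is convex in $\Q^r$ and has convex complement. The real convex hulls of these two sets are disjoint, since rational polytopes which meet have a common rational point. So there is a non-zero real affine function $\lambda_i$, possibly constant, with
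$$\{\lambda_i>0\}\cap\Q^r\subset E_i\subset\{\lambda_i\geqslant0\}.$$
Write $\lambda\sim\lambda'$ if $\lambda'$ is a positive multiple of $\lambda$.

Suppose that $E_i$ and $E_j$ agree on a half-space $\{\beta\geqslant0\}$. Then \emph{either $\lambda_i\sim\lambda_j$, or both $\lambda_i$ and $\lambda_j$ are functions of $\beta$}. Indeed, if $\lambda_i$ is not a function of $\beta$, it changes sign along a hyperplane which meets $\{\beta>0\}$, and $\lambda_j$ has to change sign there in the same way. By (ii), for almost every $E$ this alternative applies to $(E_{i-1},E_i)$ with $\beta=\beta_i$, and to $(E_0,E_k)$ with $\beta=\gamma$.

We claim that $\lambda_0\sim\lambda_k$. Otherwise both are functions of $\gamma$. They are not both constant, because $E_0$ and $E_k$ agree somewhere. Say that $\lambda_0$ is not constant; the other case is symmetric. No $\beta_i$ is proportional to $\gamma$, so $\lambda_0$ is a function of no $\beta_i$. The alternative then gives $\lambda_0\sim\lambda_1\sim\dots\sim\lambda_k$, which proves the claim.

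Fix $u$ with $\gamma(u)<0$. By the claim, almost every cut which separates $(0,u)$ from $(k,u)$ has $\lambda_0(u)=0$. For every rational $\epsilon>0$, such a cut separates $(0,u+\epsilon e)$ from $(0,u-\epsilon e)$ for some basis vector $e$. By (i), these cuts have measure $O(\epsilon)$. So $D((0,u),(k,u))=0$, contrary to (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Theorems \ref{thm1} and \ref{thm2}, it is enough that the countable subsets of the cones of the target have bi-Lipschitz embeddings in $L^1$-spaces. In (1) this holds because the cut cones are closed. In (2), the cones of $Y$ are bi-Lipschitz equivalent to median metric spaces \cite{Bow}, and these embed isometrically in $L^1$-spaces \cite{CDH}. For mapping class groups one may instead use that the cones have bi-Lipschitz embeddings in $\ell^1$-products of real trees \cite{BDS}.
\end{proof}

\section{Lyapunov exponents and roots}\label{s5}

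From now on the target is a semisimple group $G'$, whose attached objects carry a prime. We use $\chi_j$, $W_j$, $x_j$, $v_j$ for the coordinates (S1) of $N'$. In this section we put a cocycle in normal form and prove Theorem \ref{thm3}\,(1).

After a bounded perturbation, $F$ takes values in $A'N'$. We repeat the construction of Section \ref{s3} with the function $\tau(x,y)=F(x)^{-1}F(y)$, so that $A'N'$ replaces $[0,\infty)$. The formula $c(\omega,s)=\tau_\omega\bigl(o(\omega),s\,o(\omega s)\bigr)$ then defines a Borel map $c:\Omega\times S\to A'N'$ with
$$c(\omega,st)=c(\omega,s)\,c(\omega s,t).$$
The estimates of Section \ref{s3} apply to $d_\omega(1,s)=|c(\omega,s)|$. Thus $|c(\cdot,s)|\in L^p(\mu)$ for all $p<\infty$, and:
\begin{enumerate}
\item[(P1)] $|c(\cdot,s)|$ is bounded in probability, uniformly for $s$ in a compact set;
\item[(P2)] for some $\epsilon_0>0$, one has $\mu\{|c(\cdot,s)|\leqslant\epsilon_0|s|\}\to0$ as $s\to\infty$.
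\end{enumerate}
Properties (P1) and (P2) persist if we \emph{conjugate} $c$ by a measurable map $b$, that is, if we replace it by $b(\omega)^{-1}c(\omega,s)b(\omega s)$. Let $h(\omega,s)\in A'\subset\fa'$ be the projection of $c(\omega,s)$. It is an additive cocycle, unaffected by conjugations with values in $N'$.

\begin{lemma}\label{drift}
There is a linear map $\ell:\fa\to\fa'$ such that, for almost every $\omega$, one has $h(\omega,a)=\ell(a)+o(|a|)$ as $a\to\infty$ in $A$.
\end{lemma}

\begin{proof}
The ergodic theorem of Boivin and Derriennic \cite{BD}, for additive cocycles of $\Z^r$ in $L^p$ with $p>r$, gives this estimate with a linear map $\ell_\omega$ depending on $\omega$. Let $a\in A$, and let $s$ lie in $T$ or in a root group. Replacing $a$ by $a^{-1}$ if necessary, we may assume that $a^{-m}sa^m$ is bounded for $m\geqslant0$. By (P1),
$$h(\omega s,a^m)-h(\omega,a^m)=h(\omega a^m,a^{-m}sa^m)-h(\omega,s)$$
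is bounded in probability. So $\ell_{\omega s}(a)=\ell_\omega(a)$ almost everywhere. Such elements $s$ generate $S$, and we conclude by ergodicity.
\end{proof}

We call $\chi_j\circ\ell\in\fa^*$ the \emph{weight} of the coordinate $v_j$. For a convex cone $\mathcal C\subset\fa^*$, which need not contain $0$, let $N'(\mathcal C)$ be the set of elements of $N'$ whose non-zero coordinates have their weights in $\mathcal C$. The group law is polynomial and $T'$-equivariant, so each monomial in a coordinate of a product has the weight of that coordinate. It follows that $N'(\mathcal C)$ is a subgroup, and that $N'(\mathcal C_2)$ normalizes $N'(\mathcal C_1)$ when $\mathcal C_1+\mathcal C_2\subset\mathcal C_1$. We set
$$N'_\alpha=N'(\R_{>0}\alpha)\quad(\alpha\in\Phi),\qquad H=N'(\{0\})\,A'.$$
The group $H$ normalizes every $N'(\mathcal C)$. For $a\in A$, let $\bar a\in A'$ be a point nearest to $\ell(a)$. Conjugation by $\bar a$ multiplies the norm of a coordinate of weight $\lambda$ by $e^{\lambda(a)}$, up to a bounded factor.

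\begin{proposition}\label{straight}
After a conjugation with values in $N'$, for almost every $\omega$ one has $c(\omega,a)\in H$ for all $a\in A$, and $|\bar a^{-1}c(\omega,a)|=o(|a|)$.
\end{proposition}

\begin{proof}
Call a measurable map $\varphi:\Omega\to A'N'$ \emph{tempered} if $|\varphi(\omega a)|=o(|a|)$ for almost every $\omega$. Products, inverses and $A$-translates of tempered maps are tempered. Each $c(\cdot,a)$ is tempered, by the Borel--Cantelli lemma, since its length lies in $L^{r+1}$.

We show by induction on $j$ that a tempered conjugation brings all $c(\omega,a)$ into $N'_jH$. This is clear for $j=1$. Assume it for $j$. If $\chi_j\circ\ell=0$, then $N'_jH=N'_{j+1}H$. Otherwise $N'_jH/N'_{j+1}$ is the semi-direct product of $W_j$ with the image of $H$, which acts on $W_j$ through $A'$. The $W_j$-component $v(\omega,a)$ of $c(\omega,a)$ therefore satisfies
$$v(\omega,aa')=v(\omega,a)+h(\omega,a)\cdot v(\omega a,a').$$
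Choose $a_0\in A$ with $\chi_j(\ell(a_0))=-\sigma<0$, and set
$$w(\omega)=\lim_{m\to\infty}v(\omega,a_0^m)=\sum_{m\geqslant0}h(\omega,a_0^m)\cdot v(\omega a_0^m,a_0).$$
We have $h(\omega a,a_0^m)=h(\omega,aa_0^m)-h(\omega,a)$. So, by Lemma \ref{drift} and temperedness, the $m$-th term of the series for $w(\omega a)$ has norm at most $C(\omega,\epsilon)\,e^{-\sigma m+\epsilon(|a|+m)}$ for every $\epsilon>0$. Hence the series converges, and $x_j\circ w$ is tempered. Expanding $v(\omega,aa_0^m)=v(\omega,a_0^ma)$ in both ways and letting $m\to\infty$, we get
$$v(\omega,a)+h(\omega,a)\cdot w(\omega a)=w(\omega).$$
Conjugation by $x_j\circ w$ thus kills $v$. This completes the induction, and the first assertion follows.

Now write $a$ as a word of length $O(|a|)$ in generators of $A$. The $N'$-component of $c(\omega,a)$ is a product of $O(|a|)$ terms. Each term is the $N'$-component of some $c(\omega a',e)$ conjugated by $h(\omega,a')$, where $e$ is a generator and $|a'|=O(|a|)$. Only coordinates of weight $0$ occur, so each term has matrix entries of size $e^{o(|a|)}$. The entries of a product of $M$ unitriangular matrices with entries $\leqslant R$ are polynomially bounded in $M$ and $R$. So this component has coordinates of size $e^{o(|a|)}$, and so does its conjugate by $\bar a^{-1}$. With Lemma \ref{drift}, this gives the second assertion.
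\end{proof}

We keep this normal form until the end of the paper.

\begin{lemma}\label{rays}
If $t\in T$, then $c(\omega,t)\in H$ almost everywhere. If $1\neq x\in U_\alpha$, then almost everywhere $c(\omega,x)\in N'_\alpha H$ and $c(\omega,x)\notin H$.
\end{lemma}

\begin{proof}
Let $s\in S$ and $a\in A$ be such that $a^{-m}sa^m$ is bounded for $m\geqslant0$, and write $b_m=\overline{a^m}$. We have
$$c(\omega,a^m)^{-1}\,c(\omega,s)\,c(\omega s,a^m)=c(\omega a^m,a^{-m}sa^m).$$
By (P1) and Proposition \ref{straight}, $|b_m^{-1}c(\omega,s)b_m|/m$ tends to $0$ in probability. So the $N'$-component of $c(\omega,s)$ has no non-zero coordinate of a weight $\lambda$ with $\lambda(a)<0$. For $s=t$ this applies to every $a$, and only the weight $0$ remains. For $s=x$ it applies whenever $\alpha(a)\geqslant0$, and only the weights in $\R_{\geqslant0}\alpha$ remain. Since $N'(\R_{\geqslant0}\alpha)=N'_\alpha\rtimes N'(\{0\})$, both inclusions follow.

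Now take $a$ with $\alpha(a)>0$, and set $s_m=a^mxa^{-m}$. By (S2), $|s_m|$ grows linearly in $m$. We have
$$c(\omega,s_m)=c(\omega,a^m)\,c(\omega a^m,x)\,c(\omega s_m,a^m)^{-1}=b_m\,g_m(\omega)\,b_m^{-1},$$
where $|g_m|/m\to0$ in probability, by Proposition \ref{straight} and invariance of $\mu$. On the event $\{c(\omega a^m,x)\in H\}$ we have $g_m(\omega)\in H$, so conjugation by $b_m$ changes its coordinates by bounded factors only. Thus $|c(\omega,s_m)|/m$ tends to $0$ in probability on this event. By (P2), the measure of the event tends to $0$. But this measure equals $\mu\{c(\cdot,x)\in H\}$ for every $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}\,(1)]
By Lemma \ref{rays}, $N'_\alpha\neq\{1\}$ for every $\alpha\in\Phi$. So $\alpha$ is a positive multiple of some $\chi\circ\ell$, and the same follows for all roots. As the roots span $\fa^*$, the map $\ell$ is injective.
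\end{proof}

\section{Commutation relations}\label{s6}

We now extract from $c$ homomorphisms on root groups, and we prove Theorem \ref{thm3}\,(2).

Let $\mathcal C_+$ be the cone of non-zero combinations of positive roots with non-negative coefficients. By Lemma \ref{rays}, for each $s\in S$ the element $c(\omega,s)$ lies almost surely in $N'(\mathcal C_+)\rtimes H$. Write accordingly
$$c(\omega,s)=u(\omega,s)\,z(\omega,s).$$
Then $z$ is a cocycle with values in $H$. Let $\mathcal G$ be the group of classes of measurable maps $\Omega\to N'(\mathcal C_+)$. The group $S$ acts on it by automorphisms:
$$(s\cdot\varphi)(\omega)=z(\omega,s)\,\varphi(\omega s)\,z(\omega,s)^{-1}.$$
The elements $u(s)=u(\cdot,s)$ of $\mathcal G$ satisfy
\begin{equation}\label{coc}
u(st)=u(s)\,\bigl(s\cdot u(t)\bigr).
\end{equation}
Lemma \ref{rays} says that $u$ is trivial on $T$, and that for $1\neq x\in U_\alpha$ the map $u(x)$ takes its values in $N'_\alpha\setminus\{1\}$.

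\begin{lemma}\label{comm}
Let $x\in U_\alpha$ and $y\in U_\beta$, where $\alpha\neq\beta$ in $\Phi$. Then
$$y\cdot u(x)=u(x)\qquad\text{and}\qquad u([x,y])=[u(x),u(y)].$$
\end{lemma}

\begin{proof}
Let $\mathcal C=\R_{\geqslant0}\alpha+\R_{>0}\beta$. The group $N'_\alpha$ normalizes $N'(\mathcal C)$ and meets it trivially. Set $y'=x^{-1}yx$. By (S3) and \eqref{coc}, both $u(y)$ and $u(y')$ take their values in $N'(\mathcal C)$. The relation $yx=xy'$ gives
$$u(y)\,\bigl(y\cdot u(x)\bigr)=u(x)\,\bigl(x\cdot u(y')\bigr).$$
Reducing modulo $N'(\mathcal C)$, we get $y\cdot u(x)=u(x)$.

By (S3) and what we just proved, $w=[x,y]$ fixes both $u(x)$ and $u(y)$. So the relation $xy=wyx$ gives $u(x)u(y)=u(w)u(y)u(x)$.
\end{proof}

We shall evaluate at points of $\Omega$ as follows. Suppose that the restriction of $u$ to a closed subgroup $V\subset N$ is a homomorphism. By Fubini's theorem and \cite[Th.\ B.2 and B.3]{Z}, for almost every $\omega$ the map $u(\omega,\cdot)$ agrees almost everywhere on $V$ with a continuous homomorphism $\phi_\omega:V\to N'$. The elements $y\in V$ such that
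\begin{equation}\label{eval}
u(\omega,y)=\phi_\omega(y)\quad\text{for almost every }\omega
\end{equation}
form a conull subgroup of $V$. So \eqref{eval} holds for every $y\in V$.

\begin{proof}[Proof of Theorem \ref{thm3}\,(2)]
We use the split subgroup of (S4). Let $\theta$ be its highest root, which is not simple. Choose a factor $G'_1$ of $G'$, over a field $k'$, such that the projection $u_1$ of $u$ to this factor is non-trivial on $V_\theta$.

By \eqref{chev}, $V_\theta$ lies in the group generated by the other root groups. By Lemma \ref{comm}, it therefore fixes $u(y)$ for all $y\in V_\theta$. So $u$ is a homomorphism on $V_\theta$. By \eqref{eval}, there is a non-trivial continuous homomorphism from $(k,+)$ to $N'\cap G'_1$. Its first non-zero coordinate is a non-trivial continuous homomorphism to a vector space over $k'$.

This forces $k$ and $k'$ to have the same type. If $k=\R$, the image is connected, so $k'=\R$. If $k$ has characteristic $p$, the image has exponent $p$, so $k'$ has characteristic $p$. If $k$ is $p$-adic, the image is divisible and its elements satisfy $p^mv\to0$, so $k'$ is $p$-adic.

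Let $\Psi$ be the set of positive roots $\gamma$ such that $u_1$ is non-trivial on $V_\gamma$. Let $\gamma\in\Psi$ be non-simple, and apply \eqref{chev} to an element $w_\gamma$ with $u_1(w_\gamma)\neq1$. Lemma \ref{comm} gives
$$[u_1(x),u_1(y)]=\prod_\varepsilon u_1(w_\varepsilon).$$
The factors on the right involve pairwise disjoint sets of coordinates. Looking at the first non-zero coordinate, we see that the product is non-trivial. So $\beta$ and $\delta$ belong to $\Psi$. By induction on the height, $\theta$ is a combination of simple roots lying in $\Psi$. Hence $\Psi$ contains all simple roots. Each of them is then a multiple of $\chi\circ\ell$ for a root $\chi$ of $G'_1$, and so $\rk G'_1\geqslant\rk G$.
\end{proof}

\section{The real case}\label{s7}

In this section $G$ and $G'$ are real, and $G$ has no factor of rank one. We denote by $\fn'_{(\lambda)}$ the sum of the root spaces of $\fn'$ of weight $\lambda\in\fa^*$. This is a grading of $\fn'$, and we grade $\fn$ by the roots.

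\begin{proof}[Proof of Theorem \ref{thm3}\,(3)]
It is enough to construct an injective graded linear map $\phi:\fn\to\fn'$ which preserves the required brackets of root vectors. We then set $\psi=\ell\oplus\phi$.

\smallskip\noindent{\bf Non-simple roots.}
Let $V$ be the product of the $U_\gamma$ for non-simple $\gamma\in\Phi$. It is a closed connected normal subgroup of $S$; call $\mathfrak v$ its Lie algebra. The simple root groups generate $N$. So, by Lemma \ref{comm}, $N$ fixes $u(y)$ whenever $y$ lies in a non-simple root group. By \eqref{coc}, $u$ is a homomorphism on $V$, and its values there are fixed by $N$. Let $\phi_\omega:V\to N'$ be as in \eqref{eval}, and use the same symbol for its differential. Since $u(tyt^{-1})=t\cdot u(y)$ for $t\in T$, we have almost everywhere
\begin{equation}\label{equi}
\phi_\omega=\Ad z(\omega,n)\circ\phi_{\omega n}\quad(n\in N),\qquad
\phi_\omega\circ\Ad t=\Ad z(\omega,t)\circ\phi_{\omega t}\quad(t\in T).
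\end{equation}

Let $X\in\fg_\gamma\subset\mathfrak v$, and let $v(\omega)$ be the component of weight $\lambda$ of $\phi_\omega(X)$. By Proposition \ref{straight}, $\Ad z(\omega,a^m)$ preserves $\fn'_{(\lambda)}$ and multiplies norms there by $e^{m\lambda(a)+o(m)}$. So \eqref{equi} gives
$$\|v(\omega a^m)\|=e^{m(\gamma-\lambda)(a)+o(m)}\,\|v(\omega)\|.$$
If $\lambda\neq\gamma$, choose $a$ with $(\gamma-\lambda)(a)>0$. Since $\mu$ is invariant, $v$ vanishes almost everywhere. Thus $\phi_\omega$ is graded.

By \eqref{equi}, the subspace $\fg_\gamma\cap\ker\phi_\omega$ is an $S$-invariant function of $\omega$, so it is almost everywhere constant. It is zero by Lemma \ref{rays} and \eqref{eval}. Hence $\phi_\omega$ is injective on $\mathfrak v$.

\smallskip\noindent{\bf Simple roots.}
For each simple root $\alpha$, choose a basis $\mathcal B_\alpha$ of $\fg_\alpha\oplus\fg_{2\alpha}$ made of root vectors. Fix $\omega$ at which the preceding conclusions hold. We also require that the commutator identity of Lemma \ref{comm} hold at $\omega$, and that $u(\omega,\cdot)$ agree with $\phi_\omega$ on the elements of $V$ occurring in it, for $x$ and $y$ in countable dense subsets of the root groups containing the sets $\exp\mathcal B_\alpha$. Write $\phi=\phi_\omega$. Let $\mathcal V\subset N\times N'$ be the graph of $\phi$; its Lie algebra $\mathfrak V$ is graded. For $X\in\mathcal B_\alpha$, set
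$$\xi_X=\bigl(X,\log u(\omega,\exp X)\bigr)\in\fn\oplus\fn'.$$
All weights of $\xi_X$ lie in $\R_{>0}\alpha$.

By Lemma \ref{comm} and continuity of $\phi$, the element $\exp\xi_X$ normalizes $\mathcal V$. By the same lemma, $\exp\xi_X$ and $\exp\xi_Y$ commute modulo $\mathcal V$ if $X\in\mathcal B_\alpha$, $Y\in\mathcal B_\beta$ and $\alpha\neq\beta$. As $N\times N'$ is a simply connected nilpotent group, this means that
$$[\xi_X,\mathfrak V]\subset\mathfrak V\qquad\text{and}\qquad[\xi_X,\xi_Y]\in\mathfrak V.$$
Both relations pass to the homogeneous components of $\xi_X$ and $\xi_Y$. For the first one this is because $\mathfrak V$ is graded. For the second one, use also that the weights $s\alpha+t\beta$ are distinct for distinct pairs $(s,t)$.

Define $\phi(X)$, for $X\in\mathcal B_\alpha$, by requiring that $(X,\phi(X))$ be the component of $\xi_X$ which has the weight of $X$. Extending linearly, we get a graded linear map $\phi:\fn\to\fn'$. The two relations say that $[\phi X,\phi Y]=\phi[X,Y]$ for all root vectors $X$ and $Y$ which do not belong to the same simple root group.

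It remains to check injectivity on $\fg_\alpha$ and $\fg_{2\alpha}$, for $\alpha$ simple. Let $X\neq0$ lie in one of these spaces. Since $G$ has no factor of rank one, some simple root $\beta$ has negative inner product with $\alpha$. By the representation theory of $\mathfrak{sl}_2$, we have $[X,Y]\neq0$ for $0\neq Y\in\fg_\beta$. This bracket lies in $\mathfrak v$, so $[\phi X,\phi Y]=\phi[X,Y]\neq0$. Hence $\phi X\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Clearly (c) implies (b), and (b) implies (a). An embedding as in (d) integrates to an isomorphism of $\exp(\fa)N$ onto a closed subgroup of $\exp(\fa')N'$. This is a coarse embedding, so (d) implies (b).

Assume (a), and let $\psi=\ell\oplus\phi$ be as above. If $G$ is split, each space $\fg_\alpha\oplus\fg_{2\alpha}$ is a line, so $\psi$ is a homomorphism. In the other case $\ell$ is bijective and the root system of $G'$ is reduced, so $\fn'_{(\alpha)}$ and $\fn'_{(2\alpha)}$ cannot both be non-zero. Since $\phi$ is injective and graded, we get $\fn'_{(2\alpha)}=0$ and $\fg_{2\alpha}=0$. Then $\fg_\alpha$ and $\phi(\fg_\alpha)$ are both abelian, and again $\psi$ is a homomorphism. This proves (d).

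The corresponding homomorphism of groups maps $\exp\fa$ to $\exp\fa'$ and $N$ to $N'$, injectively and linearly in exponential coordinates. By (S2), it preserves lengths up to multiplicative and additive constants. This proves (c).
\end{proof}

\begin{example}
In each of the following cases there is no regular map, even after multiplying the target by a group of subexponential growth.
\begin{itemize}
\item From a product of $n+1$ non-abelian free groups to a product of $n$ real hyperbolic spaces, or from ${\rm Sp}_4(\Z)$ to ${\rm SL}_3({\bf H})$. By Theorem \ref{thm3}\,(1), neither the rank nor the number of walls can decrease.
\item From ${\rm SL}_{n+1}(\Z)$, with $n\geqslant2$, to any finite power of ${\rm SL}_n({\bf C})$. By Theorem \ref{thm3}\,(2), a single factor has to carry the rank.
\item From a cocompact lattice of ${\rm SL}_3(\Q_p)$ to ${\rm SL}_n(\R)$ or to ${\rm SL}_n(\Q_l)$ with $l\neq p$, or from ${\rm SL}_3(\Z)$ to ${\rm SL}_n({\bf F}_q((t)))$, whatever the value of $n$. By the same item, the type of the field is preserved.
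\item From ${\rm SL}_3(\Z[i])$ to ${\rm SO}(2,4)$. By Theorem \ref{thm3}\,(3), the three two-dimensional positive root spaces of the source would need three such spaces in the target, which has only two.
\end{itemize}
\end{example}

\end{document}
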